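# Every metrizable extended Choquet cone is the trace cone of a nuclear C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which topological cones occur as the cone of lower semicontinuous traces on a separable C\*-algebra. They are exactly the metrizable extended Choquet cones, and each is realized by a nuclear algebra. It follows that the primitive ideal spaces of separable C\*-algebras are exactly the second countable, locally compact, sober spaces, and that nuclear algebras realize all of them. We also determine the Cuntz semigroups of separable Razak–Jacelon stabilizations, and we answer the Trace Question of Gabe and Miller in the negative.

## 1. Introduction

For a C\*-algebra $A$, let $T(A)$ be the set of all lower semicontinuous traces $A_+\to[0,\infty]$. Following Elliott, Robert and Santiago [ERS], we say that $\tau_i\to\tau$ if
$$\limsup_i\tau_i((a-\varepsilon)_+)\le\tau(a)\le\liminf_i\tau_i(a)\qquad(a\in A_+,\ \varepsilon>0).$$
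This invariant contains the cone $T_+(A)$ of densely finite traces studied by Gabe and Miller [GM]. It also contains the ideal lattice: its idempotents are the traces $\tau_I$ that vanish on a closed ideal $I$ and are infinite elsewhere.

A *cone* is an abelian monoid with an action of the multiplicative group $(0,\infty)$ that is additive in both variables. In a *topological cone* both operations are jointly continuous. Write $x\le y$ if $x+z=y$ for some $z$. Following Moodie and Robert [MR], a topological cone is an *extended Choquet cone* if:

- $\le$ is a lattice order, and addition distributes over $\wedge$ and $\vee$;
- the topology is compact Hausdorff and has a basis of open convex sets.

The cone $T(A)$ is always an extended Choquet cone, and it is metrizable if $A$ is separable ([ERS, §3], [MR, §3]).

### Previous results

Goodearl [Go] and Blackadar [Bl] realized every metrizable Choquet simplex as a tracial state space. Moodie and Robert [MR] characterized the trace cones of AF algebras. These are the extended Choquet cones whose idempotents form an algebraic lattice in the opposite order, and in which $\{x:x\le w\}$ is connected for every idempotent $w$.

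The general range problem contains the problem of describing primitive ideal spaces. If $A$ is separable, then $\operatorname{Prim}A$ is second countable, locally compact (every point has a basis of compact neighbourhoods) and sober (every irreducible closed set is the closure of a unique point). Kirchberg called such spaces *Dini spaces* and asked whether they all occur. The following was known.

- Bratteli and Elliott [BE] realized those with a basis of compact open sets.
- Harnisch and Kirchberg [HK], building on [KR], showed that a Dini space comes from a separable nuclear algebra if and only if it receives a continuous, pseudo-open, pseudo-epimorphic map from a locally compact Polish space. This left open whether such a map always exists.
- Ioffe and Kirchberg announced the realization of coherent Dini spaces [Ki].

Finally, a recent preprint [OAI] answers a question of Robert by showing that $T(A)$ classifies $A\otimes\mathcal W\otimes\mathcal K$ for separable nuclear $A$. Here $\mathcal W$ is the Razak–Jacelon algebra and $\mathcal K$ is the algebra of compact operators.

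### New results

**Theorem A.** *For a topological cone $C$, the following are equivalent.*

1. *$C$ is a metrizable extended Choquet cone.*
2. *$C\cong T(A)$ for a separable C\*-algebra $A$.*
3. *$C\cong T(A)$ for a separable nuclear C\*-algebra $A$.*

*In (3) one can take $A=D\rtimes\mathbb Z$, where $D$ is an inductive limit of algebras $C_0((0,1],F_n)$ with each $F_n$ finite dimensional.*

**Theorem B.** *A topological space is the primitive ideal space of a separable C\*-algebra if and only if it is second countable, locally compact and sober. The algebra can always be chosen nuclear.*

**Corollary C.**

1. *The Cuntz semigroups $\operatorname{Cu}(A\otimes\mathcal W)$ with $A$ separable are exactly the countably based ordered semigroups that have real multiplication and satisfy the axioms O1–O6 of [Ro]. Nuclear algebras $A$ realize all of them.*
2. *Given [OAI], $T$ induces a bijection from the isomorphism classes of algebras $A\otimes\mathcal W\otimes\mathcal K$, with $A$ separable and nuclear, onto the isomorphism classes of metrizable extended Choquet cones.*

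The preprint [OAI] is used only in Corollary C(2). Our last result is independent of the others and answers the Trace Question of [GM].

**Proposition D.** *There are a separable type I AF algebra $A$ and a continuous linear function $T_+(A)\to[0,\infty)$ that is not evaluation at any element of the Pedersen ideal $\operatorname{Ped}(A)$.*

### Method

We replace $C$ by the cone $\mathcal D(C)$ of decreasing functions $(0,1)\to C$. The main point (Theorem 4.3) is that $\mathcal D(C)$ is always an inverse limit of finite powers of the single cone $\mathcal D([0,\infty])$. This allows us to realize $\mathcal D(C)$ by an inductive limit. We then recover $C$ as the fixed points of $u(t)\mapsto u(t/2)$ by forming a crossed product.

Crossed products of this shape were used by Kirchberg and Rørdam [KR] to describe purely infinite algebras. Section 3 extends ideas of Lazar–Lindenstrauss [LL] and Effros–Handelman–Shen [EHS] to non-cancellative cones.

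### Conventions

Throughout, $C$ is a metrizable extended Choquet cone. A map is *linear* if it is additive, positively homogeneous and preserves $0$. Terms with coefficient zero are omitted, so $0x=0$ and $0\cdot\infty=0$.

By compactness, the order of $C$ is closed and monotone nets converge. The upper set $\uparrow X$ and the lower set $\downarrow X$ generated by $X$ are compact if $X$ is compact, and convex if $X$ is convex.

Put $\omega(x)=\lim_{t\to0}tx$. Then $t\omega(x)=\omega(x)$ for $t>0$, and $x+\omega(x)=x$. If $u+h\le v+h$, then $nu+h\le nv+h$ by induction. Hence
$$u+h\le v+h\quad\Longrightarrow\quad u\le v+h/n\quad\text{for all }n.\tag{1}$$

The cone $C$ has Riesz refinement [APRT, Proposition 3.3]: if two finite sums $\sum x_i$ and $\sum y_j$ are equal, there are $z_{ij}$ with $x_i=\sum_jz_{ij}$ and $y_j=\sum_iz_{ij}$.

## 2. Separation

This section does not use the lattice axioms.

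We need Lawson's embedding theorem [La]. Let $L$ be a convex subset of a real vector space. Suppose that $L$ has a compact Hausdorff topology for which $(t,x,y)\mapsto tx+(1-t)y$ is continuous on $[0,1]\times L\times L$, and in which each point has a basis of convex neighbourhoods. Then $L$ is affinely homeomorphic to a compact convex subset of a locally convex space.

For a nonempty compact set $X\subseteq C$, put
$$X^\sharp=\bigcap\{\overline{\operatorname{conv}}\,W:\ W\supseteq X\text{ open}\}.$$

**Lemma 2.1.** *If $Q$ is a nonempty compact convex upper set, then $Q^\sharp=Q$.*

*Proof.* Let $C_0=\{x:\omega(x)=0\}$. By (1) this subcone is cancellative, so it embeds in a vector space. If $t_i\to0$ and $x_i\to x\in C_0$, then $t_ix_i\to0$, because every cluster point lies below $x/n$ for all $n$.

*Step 1: $X^\sharp=\overline{\operatorname{conv}}\,X$ for every nonempty compact $X\subseteq C_0$.*

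Let $V$ be an open convex neighbourhood of $0$. The open sets $nV$ increase and cover $C_0$, so $X^\sharp\subseteq n\overline V$ for some $n$. Hence $\omega(X^\sharp)\subseteq\overline V$. As $V$ is arbitrary, $X^\sharp\subseteq C_0$, and Lawson's theorem applies to $X^\sharp$.

Suppose $z\in X^\sharp\setminus\overline{\operatorname{conv}}\,X$. By Hahn–Banach there is a relatively open convex set $O\subseteq X^\sharp$ that contains $X$ but not $z$. Write $X=X_1\cup\dots\cup X_m$, where each $X_j$ is nonempty, compact, and contained in an open convex set $V_j$ with $\overline{V_j}\cap X^\sharp\subseteq O$. Then $X_j^\sharp\subseteq O$.

The point $z$ is a limit of convex combinations $\sum_jt_{j,n}y_{j,n}$, where $y_{j,n}$ lies in the convex hull of the $1/n$-neighbourhood of $X_j$. Along a subsequence, $t_{j,n}\to t_j$ and $y_{j,n}\to y_j\in X_j^\sharp\subseteq C_0$. Thus $z=\sum t_jy_j\in O$, a contradiction.

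*Step 2.* Let $z\in Q^\sharp$ and $w=\omega(z)$. The continuous affine map $x\mapsto x+w$ fixes $z$ and sends $Q$ onto $Q\cap(C+w)$. We may therefore replace $C$ by the cone $C+w$, whose neutral element is $w$, and assume that $\omega(z)=0$.

Choose finitely supported probability measures $\mu_n$, supported within $1/n$ of $Q$, whose barycentres converge to $z$. We may assume that $\mu_n$ converges weakly to a probability measure $\mu$ on $Q$. If $W$ is open and $\mu(W)>c>0$, then eventually $\mu_n(W)>c$. It follows that
$$z/c\in\ \uparrow\overline{\operatorname{conv}}\,W.\tag{2}$$

We claim that $\mu(C_0)=1$. The map $\omega$ is Borel. So if the claim fails, there is an open convex set $V$ with $0\notin\overline V$ and $\mu(\omega^{-1}(V))>c$ for some $c>0$. By Fatou's lemma, $\mu(nV)>c$ for large $n$. Then (2) gives $z/(cn)\in\ \uparrow\overline V$. Letting $n\to\infty$ gives $0\in\overline V$, a contradiction.

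Given $0<c<1$, choose a compact set $X\subseteq Q\cap C_0$ with $\mu(X)>c$. By (2), compactness and Step 1, we have $z/c\in\ \uparrow X^\sharp\subseteq Q$. Let $c\to1$. ∎

Let $\operatorname{Lsc}(C)$ be the set of lower semicontinuous linear maps $C\to[0,\infty]$. For $g\in\operatorname{Lsc}(C)$, let $\bar g$ be the least upper semicontinuous majorant of $g$. It is homogeneous, and it is superadditive because addition is continuous. In particular, $\bar g$ is concave and increasing.

**Lemma 2.2.** *Let $Q,K\subseteq C$ be compact and convex, and suppose that no element of $Q$ lies below an element of $K$. Then there is $g\in\operatorname{Lsc}(C)$ with $g>1$ on $Q$ and $\bar g<1$ on $K$, provided that $K\neq\emptyset$.*

*Proof.* *Step 1: if $q\not\le k$, there is $g\in\operatorname{Lsc}(C)$ with $g(q)>1\ge\bar g(k)$.*

Choose a compact convex neighbourhood $V$ of $k$ that misses $\uparrow q$. By Lemma 2.1, every compact convex upper set that misses $\downarrow V$ has a neighbourhood with the same properties. Iterating from $\uparrow q$ and taking the union, we get an open convex upper set $U\ni q$ that misses $\downarrow V$.

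The rest is a standard gauge argument (compare [Ke]). Let $B\supseteq\ \downarrow V$ be maximal among the convex sets disjoint from $U$. By maximality, $B$ is a closed lower set.

The complement of $B$ is convex. Indeed, if $x_1,x_2\notin B$, there are $t_i\in(0,1]$ and $b_i\in B$ with $t_ix_i+(1-t_i)b_i\in U$. Suppose $sx_1+(1-s)x_2\in B$. The convex combination of these two points of $U$ with weights proportional to $s/t_1$ and $(1-s)/t_2$ then lies in $B$, which is impossible.

Put $g(x)=\inf\{t>0:x/t\in B\}$. This function is homogeneous and increasing, and $\{g\le1\}=B$, so it is lower semicontinuous. It is subadditive because $B$ is convex, and superadditive because it is increasing and $C\setminus B$ is convex. This proves Step 1.

*Step 2.* We may assume that $Q\ne\emptyset$ and $K=\ \downarrow K$. The compact set $K_\infty=\bigcap_nK/n$ is closed under addition, so it has a largest element $w$. For $k\in K$ we have $(1-\frac1n)k+\frac1n(nw)\in K$, and hence $k+w\in K$.

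Given $(q,k)\in Q\times K$, Step 1 provides $g$ with $g(q)>1\ge\bar g(k+w)$. The open set $\{\bar g<2\}$ contains $K_\infty$, so it contains some $K/n$. Thus $\bar g$ is bounded on $K$. Consequently the function
$$\varphi(q',k')=g(q')-\bar g(k')\in(-\infty,\infty]$$
on $Q\times K$ is convex, lower semicontinuous, bounded below, and positive at $(q,k)$.

By compactness there are finitely many such functions $\varphi_1,\dots,\varphi_m$, coming from $g_1,\dots,g_m$, and some $\delta>0$ with $\max_i\varphi_i\ge\delta$. The convex set
$$E=\{v\in\mathbb R^m:\ \text{there is }(q,k)\text{ with }v_i\ge\varphi_i(q,k)\text{ for all }i\}$$
misses $(-\infty,\delta)^m$. So there is a probability vector $t$ with $t\cdot v\ge\delta$ on $E$. Since $E$ is bounded below, we can perturb $t$ so that all $t_i>0$ and $t\cdot v\ge\delta/2$ on $E$.

Put $g=\sum t_ig_i$. Then $\bar g\le\sum t_i\bar g_i$, so $g(q)\ge\bar g(k)+\delta/2$ on $Q\times K$. This also holds when some $g_i(q)$ is infinite, because $t_i>0$. A positive multiple of $g$ has the required properties. ∎

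For $f,g\in\operatorname{Lsc}(C)$, write $f\prec g$ if $\{\bar f\ge1\}\subseteq\{g>1\}$. By compactness and homogeneity,
$$f\prec g\quad\Longrightarrow\quad c\bar f\le g\ \text{ for some }c>1.\tag{3}$$
If $f\prec g$, then Lemma 2.2, applied to $\{\bar f\ge1\}$ and $\{g\le1\}$, gives $h$ with $f\prec h\prec g$.

A *path* is a family $e=(e_t)_{t\in[0,1]}$ in $\operatorname{Lsc}(C)$ with $e_t\prec e_s$ whenever $s<t$.

**Lemma 2.3.** *Under the hypotheses of Lemma 2.2, there is a path $e$ with $e_1>1$ on $Q$ and $\bar e_0<1$ on $K$.*

*Proof.* Obtain $e_1$ from Lemma 2.2. Then obtain $e_0$ by applying that lemma to $\{\bar e_1\ge1\}$ and $K$, so that $e_1\prec e_0$. Interpolate repeatedly to define $e_d$ for dyadic $d$. For all other $t$, put $e_t=\sup_{d>t}e_d$. ∎

## 3. Finite rank approximation

For a Choquet simplex, one can approximate finitely many affine functions $g$ by sums $\sum_jg(\lambda_j)e^j$. The following version allows infinite values by truncating the coefficients.

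**Proposition 3.1.** *Let $f_r\prec g_r$ in $\operatorname{Lsc}(C)$ for $r=1,\dots,n$, and let $1\le R<\infty$. There are $\lambda_1,\dots,\lambda_m\in C$ and paths $e^1,\dots,e^m$ such that, for every $r$,*
$$f_r\le\sum_j\min(g_r(\lambda_j),1)\,e^j_1,\qquad\sum_j\min(g_r(\lambda_j),R)\,e^j_0\le g_r.$$

*Proof.* Choose $h_r$ with $f_r\prec h_r\prec g_r$, and choose $c>1$ with $c\bar h_r\le g_r$ for all $r$. For $\lambda\in C$, define vectors in $[0,\infty)^n$ by
$$a(\lambda)_r=\min(g_r(\lambda),1),\qquad b(\lambda)_r=\min(g_r(\lambda),R).$$

*Step 1: there is a nonempty finite set $\Lambda\subseteq C$ such that, for all $p,q\in[0,\infty)^n$,*
$$a(\lambda)\cdot p\le b(\lambda)\cdot q\ \text{ for all }\lambda\in\Lambda\quad\Longrightarrow\quad\sum_rp_rh_r\le\sum_rq_rg_r.\tag{4}$$

Suppose not. Then there is a net $(p^i,q^i,\tau_i)$, with $\tau_i\in C$, such that each inequality $a(\lambda)\cdot p^i\le b(\lambda)\cdot q^i$ holds eventually, while after scaling $\tau_i$,
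$$\sum_rp^i_rh_r(\tau_i)>1>\sum_rq^i_rg_r(\tau_i).$$
Pass to a universal subnet, so that all limits below exist. Each of the $2n$ coefficients $p_r^i,q_r^i$ is eventually zero or eventually nonzero. Divide the nonzero ones into classes, putting two in the same class when their ratio has a limit in $(0,\infty)$.

Let $\alpha_r=\lim p_r^ih_r(\tau_i)$ and $\beta_r=\lim q_r^ig_r(\tau_i)$. Then $c\sum\alpha_r>1\ge\sum\beta_r$. So some class, consisting of the $p_r^i$ with $r\in I$ and the $q_r^i$ with $r\in J$, satisfies
$$c\sum_{r\in I}\alpha_r>\sum_{r\in J}\beta_r.$$
Let $(s_i)$ be one member of this class, and put
$$\lambda=\lim s_i\tau_i,\qquad p_r=\lim p_r^i/s_i,\qquad q_r=\lim q_r^i/s_i.$$
By semicontinuity, $c\alpha_r\le cp_r\bar h_r(\lambda)\le p_rg_r(\lambda)$ for $r\in I$, and $q_rg_r(\lambda)\le\beta_r$ for $r\in J$. Therefore
$$\sum_{r\in I}p_rg_r(\lambda)>\sum_{r\in J}q_rg_r(\lambda).\tag{5}$$

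For $r\notin J$, either $q_r=0$ or $q_r=\infty$. In the second case $g_r(s_i\tau_i)\le s_i/q_r^i\to0$, so $g_r(\lambda)=0$.

Fix $\delta>0$. Divide the inequality $a(\delta\lambda)\cdot p^i\le b(\delta\lambda)\cdot q^i$ by $s_i$ and take limits. On the right, the terms with $q_r=0$ tend to zero because $b(\delta\lambda)_r\le R$. The terms with $q_r=\infty$ vanish identically. We obtain
$$\sum_{r\in I}p_r\min(\delta g_r(\lambda),1)\le\delta\sum_{r\in J}q_rg_r(\lambda).$$
Dividing by $\delta$ and letting $\delta\to0$ contradicts (5). This proves Step 1.

Write $\Lambda=\{\lambda_1,\dots,\lambda_m\}$, $a_j=a(\lambda_j)$ and $b_j=b(\lambda_j)$.

*Step 2: if $\mu,\nu\in C^n$ satisfy $a_j\cdot\mu\le b_j\cdot\nu$ in $C$ for all $j$, then*
$$\sum_rh_r(\mu_r)\le\sum_rg_r(\nu_r).\tag{6}$$

Fix $\delta>0$. By induction on $j=0,\dots,m$, we find finitely many vectors $\xi_k=(p_k,q_k)\in[0,\infty)^{2n}$ and elements $\rho_k\in C$ such that
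$$\mu=\sum_kp_k\rho_k,\qquad(1+j\delta)\nu=\sum_kq_k\rho_k,\qquad a_i\cdot p_k\le b_i\cdot q_k\quad(1\le i\le j).$$
For $j=0$, use the standard basis vectors of $\mathbb R^{2n}$.

Given such a family for $j-1$, first adjoin the $n$ pairs $((0,\mathbf e_r),\delta\nu_r)$, where $\mathbf e_r$ is the $r$th basis vector of $\mathbb R^n$. Put $d_k=b_j\cdot q_k-a_j\cdot p_k$ and
$$u=\sum_{d_k<0}|d_k|\rho_k,\qquad v=\sum_{d_k>0}d_k\rho_k,\qquad y=\sum_k\min(a_j\cdot p_k,\,b_j\cdot q_k)\rho_k.$$
Then $u+y=a_j\cdot\mu\le b_j\cdot\nu\le v+y$. The adjoined pairs ensure that $\delta\,b_j\cdot\nu\le v$, so $y\le v/\delta$. By (1), $u\le(1+\frac1{N\delta})v$ for all $N$. Hence $u\le v$.

By refinement, there are $\rho_{kl},z_l\in C$, indexed by $d_k<0<d_l$, with
$$|d_k|\rho_k=\sum_l\rho_{kl},\qquad d_l\rho_l=z_l+\sum_k\rho_{kl}.$$
Keep the pairs with $d_k=0$, and replace the others by
$$\Big(\frac{\xi_k}{|d_k|}+\frac{\xi_l}{d_l},\ \rho_{kl}\Big)\quad\text{and}\quad\Big(\frac{\xi_l}{d_l},\ z_l\Big).$$
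The two sums are unchanged. The new vectors satisfy the $j$th inequality. They also satisfy the earlier ones, being positive combinations of old vectors. This completes the induction.

For $j=m$, apply (4) to each $(p_k,q_k)$, evaluate at $\rho_k$, and sum over $k$. This gives $\sum h_r(\mu_r)\le(1+m\delta)\sum g_r(\nu_r)$. Letting $\delta\to0$ proves (6).

*Step 3.* In the extended Choquet cone $C^m$, consider the compact convex sets
$$Q=\Big\{(a_j\cdot\mu)_j:\ \sum_r\bar f_r(\mu_r)\ge1\Big\},\qquad K=\Big\{(b_j\cdot\nu)_j:\ \sum_rg_r(\nu_r)\le1\Big\}.$$
By (3), $\sum\bar f_r(\mu_r)\ge1$ implies $\sum h_r(\mu_r)>1$. So by Step 2, no element of $Q$ lies below an element of $K$.

Lemma 2.3 gives a path $e$ on $C^m$ with $e_1>1$ on $Q$ and $e_0<1$ on $K$. Its restrictions $e^j$ to the coordinates are paths on $C$, and $e_t(x)=\sum_je^j_t(x_j)$. Taking $\mu$ and $\nu$ supported in the $r$th coordinate, we find for $\tau\in C$ that
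$$f_r(\tau)\ge1\ \Rightarrow\ \sum_j(a_j)_r\,e_1^j(\tau)>1,\qquad g_r(\tau)\le1\ \Rightarrow\ \sum_j(b_j)_r\,e_0^j(\tau)<1.$$
The proposition follows by homogeneity. ∎

## 4. The cone of decreasing functions

Let $\mathcal D(C)$ be the set of decreasing (that is, order-reversing) functions $u:(0,1)\to C$, modulo equality almost everywhere. Give it pointwise operations and the metric $\int_0^1d(u(t),v(t))\,dt$, where $d$ is a metric for $C$.

By Nachbin's theorem [Na], the compact metrizable ordered space $C$ embeds in $[0,1]^{\mathbb N}$. Hence decreasing functions are Borel. By Helly's selection theorem, every sequence of them has a pointwise convergent subsequence. So $\mathcal D(C)$ is a compact metrizable topological cone.

Put $H=\mathcal D([0,\infty])$, using the metric $d(x,y)=|\exp(-x)-\exp(-y)|$ on $[0,\infty]$. On $H^k=\mathcal D([0,\infty]^k)$ we use the maximum of the coordinate distances.

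A path $e$ defines a linear map
$$\pi_e:\mathcal D(C)\to H,\qquad\pi_e(u)(t)=e_t(u(t)).$$
A *path map* is a map $\mathcal D(C)\to H^k$ of the form $(\pi_{e^1},\dots,\pi_{e^k})$.

**Lemma 4.1.** *The maps $\pi_e$ are continuous and separate the points of $\mathcal D(C)$.*

*Proof.* Suppose $u_n\to u$ almost everywhere, and put $h=\pi_e(u)$. For almost every $t$ and all $s<t$,
$$h(t)\le\liminf_ne_t(u_n(t))\le\limsup_ne_t(u_n(t))\le\bar e_t(u(t))\le h(s).$$
Since $h$ is continuous almost everywhere, $\pi_e(u_n)\to h$. Continuity follows by passing to subsequences.

If $x\not\le y$, Lemma 2.3 gives a path with $e_1(x)>1>\bar e_0(y)$. This condition is open in $(x,y)$, so countably many paths serve for all such pairs. If $u\ne v$, we may assume that $u(t)\not\le v(t)$ on a set of positive measure. One of these paths then satisfies $\pi_e(u)>1>\pi_e(v)$ on a set of positive measure. ∎

**Lemma 4.2.** *Let $\pi:\mathcal D(C)\to H^k$ be a path map and let $\varepsilon>0$. There are a path map $\pi':\mathcal D(C)\to H^m$ and a continuous linear map $\gamma:H^m\to H^k$ such that:*

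*(a) $d(\gamma\pi'(u),\pi(u))\le\varepsilon$ for all $u\in\mathcal D(C)$;*

*(b) every point of $\gamma(H^m)$ is within $\varepsilon$ of $\pi(\mathcal D(C))$.*

*Proof.* Let $\pi$ be given by paths $g^1,\dots,g^k$. Choose $L>0$, $R>1$ and an integer $N\ge4$ with
$$\exp(-L)+\frac{kL}{\log R}\le\varepsilon,\qquad\frac5N\le\varepsilon.$$
Apply Proposition 3.1, with this $R$, to the pairs $g^i_{(l+1)/N}\prec g^i_{l/N}$ for $1\le i\le k$ and $0\le l<N$. We obtain points $\lambda_j$ and paths $e^j$. Let $\pi'$ be the path map given by the $e^j$, and put
$$a_{ij}(t)=g^i_t(\lambda_j),\qquad c_{ij}(t)=\min(a_{ij}(t),R^{1-t}),\qquad(\gamma h)_i=\sum_jc_{ij}h_j.$$
The $c_{ij}$ are bounded and decreasing, so $\gamma$ is a continuous linear map $H^m\to H^k$.

*(a)* Let $1\le l\le N-3$ and $l/N\le t\le(l+1)/N$. Then
$$\min\big(a_{ij}(\tfrac{l+1}N),1\big)\le c_{ij}(t)\le\min\big(a_{ij}(\tfrac lN),R\big).$$
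Since $e_1^j\le e_t^j\le e_0^j$, Proposition 3.1 gives
$$g^i_{(l+2)/N}\le\sum_jc_{ij}(t)e^j_t\le g^i_{l/N}.$$
Put $x=\pi(u)_i$ and evaluate at $u(t)$. Since $u$ is decreasing, both $(\gamma\pi'u)_i(t)$ and $x(t)$ lie between $x(\frac{l+2}N)$ and $x(\frac lN)$. By telescoping, these intervals of $t$ contribute at most $2/N$ to the distance. The three remaining intervals contribute at most $3/N$.

*(b)* Bounded functions are dense in $H$, so it suffices to treat $y=\gamma h$ with $h$ bounded. Put
$$Z_j=\{t:\ \text{there is }i\text{ with }y_i(t)\le L\text{ and }a_{ij}(t)>R^{1-t}\}.$$
Let $t_j=\inf Z_j$, with $t_j=1$ if $Z_j$ is empty. Define
$$u(t)=\sum_{j:\,t<t_j}h_j(t)\lambda_j,\qquad E(t)=\sum_{j:\,t\ge t_j}R^{1-t}h_j(t).$$
Then $u\in\mathcal D(C)$, and $x=\pi(u)$ is given by $x_i(t)=\sum_{j:\,t<t_j}a_{ij}(t)h_j(t)$.

We always have $y_i\le x_i+E$. If $y_i(t)\le L$, then $a_{ij}(t)=c_{ij}(t)$ for all $j$ with $t<t_j$, and so $x_i(t)\le y_i(t)$. Thus at each $t$ either $x_i\le y_i\le x_i+E$ or $x_i>y_i>L$. In both cases,
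$$d(x_i(t),y_i(t))\le E(t)+\exp(-L).\tag{7}$$

It remains to bound $\int E$ independently of $m$. For each $j$ with $Z_j\ne\emptyset$, choose $s_j\in Z_j$ and an index $i(j)$ witnessing this. Then
$$\int_{s_j}^1R^{1-t}h_j(t)\,dt\le\frac{R^{1-s_j}h_j(s_j)}{\log R}=\frac{c_{i(j)j}(s_j)h_j(s_j)}{\log R}.$$
Fix an index $i$ that occurs as some $i(j)$, and let $s$ be the least $s_j$ with $i(j)=i$. Since the functions $c_{ij}h_j$ decrease,
$$\sum_{j:\,i(j)=i}c_{ij}(s_j)h_j(s_j)\le y_i(s)\le L.$$
Summing over $i$ and letting $s_j\to t_j$ gives $\int_0^1E\le kL/\log R$. By (7), $d(x,y)\le\varepsilon$. ∎

**Theorem 4.3.** *The cone $\mathcal D(C)$ is isomorphic to the inverse limit of a sequence of cones $H^{k_n}$ with continuous linear connecting maps.*

*Proof.* Write $X=\mathcal D(C)$. We choose path maps $\pi_n:X\to H^{k_n}$, numbers $\eta_n\in(0,1]$, and continuous linear maps $\gamma_n:H^{k_{n+1}}\to H^{k_n}$. Put $\gamma_{l,n}=\gamma_l\cdots\gamma_{n-1}$ and $\varepsilon_n=2^{-n-2}\min_{l\le n}\eta_l$. We require, for all $l\le n$:

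1. $d(u,v)\ge1/n$ implies $d(\pi_nu,\pi_nv)\ge\eta_n$;
2. $\gamma_{l,n+1}\pi_{n+1}$ is uniformly within $\varepsilon_n$ of $\gamma_{l,n}\pi_n$;
3. every point in the range of $\gamma_{l,n+1}$ is within $\varepsilon_n$ of $\gamma_{l,n}\pi_n(X)$.

By Lemma 4.1 and compactness, any path map satisfies condition 1 for some $\eta_n$ once finitely many paths are appended to it. Given $\pi_n$, conditions 2 and 3 follow from Lemma 4.2 and the uniform continuity of the $\gamma_{l,n}$. We then append paths to $\pi_{n+1}$ to obtain condition 1, and let $\gamma_n$ ignore the new coordinates.

By condition 2, the uniform limits $\Pi_l=\lim_n\gamma_{l,n}\pi_n$ exist. They define a continuous linear map $\Pi:X\to\varprojlim H^{k_l}$. Since $\Pi_l$ is within $\eta_l/4$ of $\pi_l$, condition 1 shows that $\Pi$ is injective.

Let $(y_l)$ belong to the inverse limit. By condition 3, $y_l$ lies in the closure of the compact set $\Pi_l(X)$. So the sets $\Pi_l^{-1}(y_l)$ are nonempty. They are also compact and decreasing, so they have a common point. Thus $\Pi$ is a continuous linear bijection between compact Hausdorff cones, hence an isomorphism. ∎

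## 5. Proof of Theorem A

Let $\mathcal Q$ be the universal UHF algebra. Let $\mathscr A$ be the class of sequential inductive limits of algebras $C_0((0,1],F)$ with $F$ finite dimensional. Its members are separable and nuclear, and have stable rank one. Write $d_\tau(a)=\lim_n\tau(a^{1/n})$. We use three groups of published results.

**(F1)** The functor $T$ turns inductive limits into inverse limits [ERS, §3]. In particular, restriction gives $T(B\otimes\mathcal Q)\cong T(B)\cong T(B\otimes\mathcal K)$.

**(F2)** Write $f\lhd g$ if $f\le cg$ for some $c<1$ and $f$ is continuous wherever $g$ is finite. Let $L(C)$ be the set of suprema of $\lhd$-increasing sequences in $\operatorname{Lsc}(C)$.

For exact $B$, the map $\tau\mapsto d_\tau$ identifies $T(B)$ with the cone of functionals on $\operatorname{Cu}(B)$ [ERS, §4]. In $L(T(B))$, one has $f\ll g$ exactly when $f\le h\lhd g$ for some $h\in L(T(B))$ [Ro, §§3.1–3.2]. If $B$ is also $\mathcal Z$-stable and has no nonzero simple subquotient, then $[a]\mapsto(\tau\mapsto d_\tau(a))$ is an isomorphism $\operatorname{Cu}(B)\to L(T(B))$ [ERS, §6].

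**(F3)** The algebras $C_0((0,1],F)$ are projective [Lo], so $\mathscr A$ is closed under sequential inductive limits [Th, §3]. If $B_1,B_2\in\mathscr A$ and $B_2$ is stable, then every Cu-morphism $\operatorname{Cu}(B_1)\to\operatorname{Cu}(B_2)$ is induced by a \*-homomorphism [CES, Theorem 1].

A *model for $C$* is an algebra $B\in\mathscr A$ with $B\cong B\otimes\mathcal Q\otimes\mathcal K$, together with an isomorphism $T(B)\cong\mathcal D(C)$.

**Lemma 5.1.** *Let $B_1,B_2$ be models for $C_1,C_2$. Every continuous linear map $\gamma:T(B_2)\to T(B_1)$ is induced by a \*-homomorphism $B_1\to B_2$.*

*Proof.* We first show that a model has no nonzero simple subquotient. Let $I\subsetneq J$ be closed ideals, and let $u,v\in\mathcal D(C)$ correspond to $\tau_I,\tau_J$. For $s\in[0,1]$, the elements $v+1_{(0,s)}u$ are idempotents between $v$ and $u$, and they move continuously from $v$ to $u$. So some ideal lies strictly between $I$ and $J$.

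Models absorb $\mathcal Q$, and hence $\mathcal Z$. By (F2), $\operatorname{Cu}(B_i)=L(T(B_i))$. The map $f\mapsto f\circ\gamma$ preserves sums, order, increasing suprema and $\lhd$, so it is a Cu-morphism.

By (F3) it is induced by a \*-homomorphism $\phi$. Thus $d_\tau(\phi(a))=d_{\gamma\tau}(a)$ for all positive $a$. Since $\tau(a)=\int_0^\infty d_\tau((a-t)_+)\,dt$, we get $\tau\circ\phi=\gamma\tau$. ∎

The next construction is a variant of the one in [Rø], with different multiplicities.

**Lemma 5.2.** *The cone $[0,\infty]$ has a model.*

*Proof.* Let $(s_n)$ be dense in $(0,1)$, and put $(\psi_nf)(t)=f(\min(t,s_n))$. Let $B$ be the inductive limit of the algebras $C_0((0,1],M_{r_n})$, with $r_{n+1}=(2^n+1)r_n$, under the maps
$$f\mapsto\operatorname{diag}(f,\dots,f,\psi_nf)\qquad(2^n\text{ copies of }f).$$
After rescaling the matrix traces, (F1) identifies $T(B)$ with the cone of sequences $(\mu_n)$ in $T(C_0((0,1]))$ that satisfy
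$$\mu_n=\mu_{n+1}+2^{-n}\mu_{n+1}\circ\psi_n.\tag{8}$$

Define the *tail* of $\mu$ by $\hat\mu(t)=d_\mu((\mathrm{id}-t)_+)$. It is decreasing and right continuous. If $\mu_i\to\mu$, then $\hat\mu(t)\le\liminf\hat\mu_i(t)$, and $\limsup\hat\mu_i(t)\le\hat\mu(s)$ for $s<t$. So $\mu\mapsto\hat\mu$ is a continuous linear map into $H$.

By (8), $\hat\mu_n=(1+2^{-n}1_{(0,s_n)})\hat\mu_{n+1}$. Hence $h=\lim_n\hat\mu_n$ exists, and
$$\hat\mu_n=G_nh,\qquad\text{where}\quad G_n=\prod_{m\ge n}\big(1+2^{-m}1_{(0,s_m)}\big).$$
Since $G_n\to1$ uniformly, the linear map $T(B)\to H$ given by $(\mu_n)\mapsto h$ is continuous.

If $h\in H$ is bounded, the finite measures on $(0,1]$ with tails $G_nh$ satisfy (8). So the map has dense range, and it is onto by compactness.

For injectivity, we recover $\mu_n$ from $h$. Let $t_0=\sup\{t:h(t)=\infty\}$, with $t_0=0$ if this set is empty. On $C_0((t_0,1])$, the trace $\mu_n$ is integration against the Radon measure with tail $G_nh$. If $f\ge0$ lies outside this ideal, choose $m\ge n$ with $s_m<t_0$ and $f(s_m)>0$. Then
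$$\mu_n(f)\ge2^{-m}\mu_{m+1}(\psi_mf)\ge2^{-m}f(s_m)\hat\mu_{m+1}(s_m)=\infty.$$
Thus $T(B)\cong H$, and $B\otimes\mathcal Q\otimes\mathcal K$ is a model. ∎

The last lemma is a standard Rokhlin averaging argument. We give the details because our traces need not be densely finite.

**Lemma 5.3.** *There is $\sigma\in\operatorname{Aut}(\mathcal Q)$ such that, for every separable C\*-algebra $D$ and every $\beta\in\operatorname{Aut}(D)$, restriction to $D\otimes1$ is an isomorphism*
$$T\big((D\otimes\mathcal Q)\rtimes_{\beta\otimes\sigma}\mathbb Z\big)\cong\{\tau\in T(D):\tau\circ\beta=\tau\}.$$

*Proof.* Write $\mathcal Q=\bigotimes_{n\ge2}M_n$, and let $\sigma$ be the product of the conjugations by cyclic shifts. There are unitaries $v_n\in M_n$ with $\sigma(v_n)=\exp(2\pi i/n)v_n$.

Let $\alpha=\beta\otimes\sigma$, let $A$ be the crossed product, and let $E:A\to D\otimes\mathcal Q$ be the canonical expectation. Regard the $v_n$ as multipliers of $A$, and put
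$$E_n(x)=\frac1n\sum_{l=0}^{n-1}v_n^lxv_n^{-l}.$$
Then $E_n(x)\to E(x)$ in norm. It suffices to check this on monomials whose coefficient involves only finitely many factors of $\mathcal Q$, where it is immediate.

Traces on $A$ restrict to $\alpha$-invariant traces on $D\otimes\mathcal Q$. Conversely, if $\tau$ is such an invariant trace, then $\tau\circ E\in T(A)$. Indeed, in terms of the Fourier coefficients $x_n$ of $x$, the series $E(xx^*)=\sum x_nx_n^*$ and $E(x^*x)=\sum\alpha^{-n}(x_n^*x_n)$ converge in norm.

By (F1) and compactness, it remains to show that $\tau=\tau\circ E$ for every $\tau\in T(A)$. Let $a\in A_+$. Since $\tau(E_n(a))=\tau(a)$, lower semicontinuity gives $\tau(E(a))\le\tau(a)$.

For the reverse inequality, assume $\tau(E(a))<\infty$. The positive elements of $D\otimes\mathcal Q$ with finite trace generate an invariant closed ideal. It has the form $I\otimes\mathcal Q$, and $\tau$ is finite on its Pedersen ideal. It contains $E(a)$, so $a\in(I\otimes\mathcal Q)\rtimes\mathbb Z$ by faithfulness of the expectation on the quotient.

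Choose an approximate unit $(z_k)$ of $I$ in $\operatorname{Ped}(I)$, and identify $z_k$ with $z_k\otimes1$. Then $z_kaz_k\to a$. The functional $x\mapsto\tau(z_kxz_k)$ is bounded. It is invariant under each $E_n$, because $z_k$ commutes with $v_n$. So it is invariant under $E$, and
$$\tau(a)\le\liminf_k\tau(z_kaz_k)=\liminf_k\tau(z_kE(a)z_k)\le\tau(E(a)).\qquad∎$$

**Proof of Theorem A.** Only (1)⇒(3) needs proof.

By Theorem 4.3, $\mathcal D(C)\cong\varprojlim(H^{k_n},\gamma_n)$. Let $B_0$ be the model from Lemma 5.2. Then $B_0^{\oplus k}$ is a model for $[0,\infty]^k$. So Lemma 5.1 lifts each $\gamma_n$ to a \*-homomorphism $B_0^{\oplus k_n}\to B_0^{\oplus k_{n+1}}$. By (F1) and (F3),
$$B=\big(\varinjlim B_0^{\oplus k_n}\big)\otimes\mathcal Q\otimes\mathcal K$$
is a model for $C$.

Define a continuous linear map $\theta:\mathcal D(C)\to\mathcal D(C)$ by $(\theta u)(t)=u(t/2)$. If $\theta u=u$, then for almost every $t$ we have $u(t)=\lim_nu(2^{-n}t)=\sup u$. So the fixed points of $\theta$ are the constant functions, and they form a copy of $C$.

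By Lemma 5.1, $\theta$ is induced by an endomorphism $\phi$ of $B$. Let $B_\infty\in\mathscr A$ be the limit of
$$B\xrightarrow{\ \phi\ }B\xrightarrow{\ \phi\ }B\xrightarrow{\ \phi\ }\cdots.$$
Applying $\phi$ at every stage defines an automorphism $\beta$ of $B_\infty$. By (F1), $T(B_\infty)$ consists of the sequences $(u_n)$ with $u_n=\theta u_{n+1}$, and $\beta$ acts by $(u_n)\mapsto(\theta u_n)$. The invariant traces are therefore the constant sequences of fixed points of $\theta$.

By Lemma 5.3, the separable nuclear algebra $A=(B_\infty\otimes\mathcal Q)\rtimes_{\beta\otimes\sigma}\mathbb Z$ satisfies $T(A)\cong C$. ∎

## 6. Primitive ideal spaces and Cuntz semigroups

**Proof of Theorem B.** The necessity of the conditions is classical; see [HK].

Conversely, let $X$ be second countable, locally compact and sober. Let $C$ be the set of closed subsets of $X$, with union as addition and with $tF=F$ for all $t>0$. The order is inclusion, so the lattice axioms hold.

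Give $C$ the Fell topology, generated by the sets
$$\{F:F\cap U\ne\emptyset\}\quad(U\text{ open}),\qquad\{F:F\cap K=\emptyset\}\quad(K\text{ compact}).$$
This topology is compact Hausdorff [Fe], and it is second countable because $X$ is second countable and locally compact. Union is continuous. The generating sets are closed under unions, so they are convex. Thus $C$ is a metrizable extended Choquet cone in which every element is idempotent.

Theorem A gives a separable nuclear algebra $A$ with $T(A)\cong C$. The lattice of idempotents of $T(A)$ is isomorphic to the lattice of closed subsets of $\operatorname{Prim}A$. So $X$ and $\operatorname{Prim}A$ have isomorphic lattices of closed sets. Both spaces are sober, so they are homeomorphic. ∎

**Proof of Corollary C.** Let $F(S)$ denote the cone of functionals on $S$. Robert [Ro, §§3.1–3.2 and Theorem 5.1.2] proved that
$$\operatorname{Cu}(A\otimes\mathcal W)\cong L(F(\operatorname{Cu}A)),\qquad F(L(F(S)))\cong F(S),$$
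and that $L(F(S))$ is the realification of $S$. In particular, $L(F(S))$ has real multiplication, and it is isomorphic to $S$ when $S$ has real multiplication. Cuntz semigroups of separable algebras are countably based and satisfy O1–O6 [Ro, §5]. This gives necessity in (1).

Conversely, if $S$ has the listed properties, then $F(S)$ is an extended Choquet cone ([Ro, Theorem 4.1.2], [MR, §3]). It is metrizable because $S$ is countably based. By Theorem A, choose a separable nuclear $A$ with $T(A)\cong F(S)$. Then $\operatorname{Cu}(A\otimes\mathcal W)\cong L(F(S))\cong S$.

The same formulas give $T(A\otimes\mathcal W\otimes\mathcal K)\cong T(A)$ for nuclear $A$. So the map in (2) is surjective by Theorem A and injective by [OAI]. ∎

## 7. The Trace Question

Recall that $T_+(A)$ carries the topology of pointwise convergence on $\operatorname{Ped}(A)$, the minimal dense two-sided ideal of $A$.

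**Proof of Proposition D.** Work in the product $\prod_{n\ge1,\,k\ge2}M_k$. Let $p$ have entry $e_{11}$ in every position. Let $q_n$ have entry $1$ in the positions $(n,k)$ for all $k$, and $0$ elsewhere. Let $A$ be generated by $J=\bigoplus_{n,k}M_k$, by $p$, and by the $q_n$.

Finitely many summands of $J$ and finitely many of these projections generate a finite-dimensional algebra, so $A$ is AF. It is type I because $A/J$ is commutative.

Let $\mathcal I$ consist of those $a\in A$ for which there is $n_0$ such that the ranks of the entries $a_{n,k}$, for $n\ge n_0$ and $k\geq2$, are bounded. This is a dense two-sided ideal, so it contains $\operatorname{Ped}(A)$.

For $a\in A$ and fixed $n$, there are scalars $\alpha,\beta$ with $a_{n,k}=\alpha e_{11}+\beta1+c_k$ and $\|c_k\|\to0$. If the ranks of these entries are bounded, then $\beta=0$ and the ranks of the $c_k$ are bounded. Hence $\operatorname{Tr}(a_{n,k})\to\alpha$. We conclude that
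$$a\in\operatorname{Ped}(A)\quad\Longrightarrow\quad\lim_k\operatorname{Tr}(a_{n,k})\text{ exists for all large }n.\tag{9}$$

Let $b_n\in J$ have entry $k^{-1}1$ in position $(n,k)$ for even $k$, and $0$ in all other positions. Projections belong to $\operatorname{Ped}(A)$, so $p$ and $b_n=q_nb_n$ do too. Every $\tau\in T_+(A)$ is bounded on $q_nA$, and therefore
$$\tau(b_n)=\sum_{k\text{ even}}\tau\big(e_{11}^{(n,k)}\big)\le\tau(p).$$
So the series $f(\tau)=\sum_n2^{-n}\tau(b_n)$ converges uniformly on each of the open sets $\{\tau:\tau(p)<N\}$, which cover $T_+(A)$. Thus $f$ is continuous and linear.

At the trace $a\mapsto\operatorname{Tr}(a_{n,k})$, the function $f$ takes the value $2^{-n}$ for even $k$ and $0$ for odd $k$. By (9), $f$ is not evaluation at an element of $\operatorname{Ped}(A)$. ∎
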